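\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Tup}{\operatorname{Tup}}
\newcommand{\Yinf}{Y_{\infty}}
\newcommand{\Ynva}{Y_{\mathrm{nva}}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Inner amenability and property Gamma\\ for torsion-free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the von Neumann algebra of a torsion-free ICC group has property Gamma if and only if the group is inner amenable. This converse to Effros' theorem holds, more generally, for every ICC group containing no infinite direct sum of non-trivial finite groups; by Vaes' example, the restriction cannot be dropped. We also give a group-theoretic condition that implies the McDuff property, and that is equivalent to it for groups of finite cohomological dimension. For such groups, property Gamma without the McDuff property always comes from a commensurated free abelian subgroup, as it does for Baumslag--Solitar groups.
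\end{abstract}

\section*{Introduction}

Murray and von Neumann \cite{MvN} showed that the von Neumann algebra $L(G)$ of an infinite group $G$ is a $\mathrm{II}_1$ factor exactly when $G$ has infinite conjugacy classes (is \emph{ICC}), and they introduced property Gamma to tell two such factors apart. Effros \cite{Eff} set out to read property Gamma off the group. He proved that it forces $G$ to be \emph{inner amenable}, meaning that $G\setminus\{1\}$ carries a mean invariant under conjugation, and he asked whether the converse holds. Vaes \cite{Vae} constructed a counterexample, and Li \cite{Li} has recently given a finitely generated one.

Inner amenability can be tested in many classes of groups. Stalder \cite{Sta} gave a sufficient condition for HNN extensions, which covers all Baumslag--Solitar groups. Duchesne, Tucker-Drob and Wesolek \cite{DTW} found necessary and sufficient conditions for non-degenerate amalgams and non-ascending HNN extensions, and Tucker-Drob \cite{TD} did so for linear groups. Property Gamma has had to be checked separately, by constructing central sequences in each family. This was done by Ozawa for HNN extensions of Baumslag--Solitar type (see \cite[Theorem 1.4]{Kid}), and in \cite{KP,BD} for several families of permutation groups.

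The groups of Vaes and Li both contain an infinite direct sum of finite groups. Our aim is to show that every counterexample does. All groups below are countable.

\begin{Thm}\label{Main}
Let $G$ be an ICC group that contains no infinite direct sum of non-trivial finite groups. Then $L(G)$ has property Gamma if and only if $G$ is inner amenable.

In particular, the equivalence holds if $G$ is torsion-free or virtually torsion-free, or if its finite subgroups have bounded order.
\end{Thm}

Thus no counterexample has finite virtual cohomological dimension; finiteness properties of counterexamples are the subject of \cite[Question 6.3]{BZ}. It also follows that, among the groups of Theorem \ref{Main}, inner amenability depends only on the factor $L(G)$.

The theorem rests on a criterion valid for all ICC groups. Let $G$ act by simultaneous conjugation on the set $\Tup(G)=\bigsqcup_{k\geqslant 1}G^k$ of finite tuples, and write $\gen{y}$ for the subgroup generated by a tuple $y$. The subsets
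\[
\Yinf=\{y:\gen{y}\text{ is infinite}\},\qquad
\Ynva=\{y:\gen{y}\text{ is not virtually abelian}\}
\]
are invariant. A $G$-set is called \emph{amenable} if it carries an invariant mean.

\begin{Thm}\label{Criteria}
Let $G$ be an ICC group.
\begin{enumerate}
\item[(a)] If $\Yinf$ is amenable, then $L(G)$ has property Gamma.
\item[(b)] If $\Ynva$ is amenable, then $L(G)$ is a McDuff factor.
\end{enumerate}
\end{Thm}

Under a finiteness assumption, satisfied by every group of finite cohomological dimension, these conditions determine which central sequences exist. A commensurated subgroup $A\cong\Z^d$ of $G$ gives a homomorphism $G\to GL(A\otimes\Q)$, whose image we call the \emph{holonomy} of $A$.

\begin{Thm}\label{Structure}
Let $G$ be a torsion-free ICC group whose abelian subgroups have bounded rank.
\begin{enumerate}
\item[(a)] The factor $L(G)$ is McDuff if and only if $\Ynva$ is amenable.
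\item[(b)] If $L(G)$ is not McDuff, then it has property Gamma if and only if $G$ has a commensurated subgroup $A\cong\Z^d$, $d\geqslant 1$, with amenable holonomy.
\end{enumerate}
\end{Thm}

For the groups considered in \cite{Sta} we obtain the following criterion.

\begin{Cor}\label{HNN}
Let $G=HNN(\Lambda,H,K,\phi)$ be ICC, with $H\neq\Lambda\neq K$, and suppose that the finite subgroups of $\Lambda$ have bounded order. Then $L(G)$ has property Gamma if and only if $\Lambda$ carries an atomless conjugation invariant mean $m$ with $m(H)=1$ and $m(\phi(E))=m(E)$ for all $E\subseteq H$.
\end{Cor}

Inner amenability provides almost central unit vectors in $L^2(L(G))$, but they may live on projections of small trace. By Connes \cite{Con76}, this does no harm if they almost commute with all of $L(G)$. Here they are only known to almost commute with the group elements. In \cite{KT,KP,BD}, bounded sequences are built from elements indexed by a F{\o}lner set, using their independence or their explicit form. We assume nothing about the relations between these elements. Instead, we average a very fine partition of unity over the F{\o}lner set, take square roots, and add them with random signs. For the McDuff property we also use a form of Popa's local quantization \cite{Pop}; the passage from small non-commuting elements to large ones is in the spirit of \cite{Mar}. The proof of Theorem \ref{Structure} uses the relative products of \cite[Section 3]{DTW}.

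We do not characterize property Gamma among groups that contain an infinite direct sum of finite groups. Both possibilities occur for inner amenable groups of this kind, as Vaes' group and the group of finitary permutations of $\mathbb N$ show.

\paragraph{Structure of the article} Section \ref{Prelim} collects the definitions and three lemmas. Section \ref{Gamma} deals with property Gamma and Section \ref{McDuff} with the McDuff property. Section \ref{Comm} relates central sequences to commensurated subgroups. Each of the last three sections ends with examples.

\section{Preliminaries}\label{Prelim}

\paragraph{Amenable actions} Let $Z$ be a countable $G$-set. For a finite set $S\subseteq G$ and $f\in\ell^1(Z)$, put
\[
\delta_S(f)=\sum_{s\in S}\|sf-f\|_1 .
\]
The set $Z$ is amenable if and only if, for all $S$ and $\varepsilon>0$, there is a finitely supported probability measure $\nu$ on $Z$ with $\delta_S(\nu)\leqslant\varepsilon$. Suppose that an invariant subset $Y\subseteq Z$ is not amenable (the empty set is allowed). Applying the criterion to restrictions to $Y$, we find a finite set $S$ and $\kappa>0$ such that
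\begin{equation}\label{Gap}
\nu(Y)\leqslant\kappa\,\delta_S(\nu)\quad\text{for every probability measure $\nu$ on $Z$.}
\end{equation}
The quantity $\delta_S$ does not increase under equivariant maps, and probability measures satisfy $\delta_S(\nu\times\nu')\leqslant\delta_S(\nu)+\delta_S(\nu')$. A sequence $(\nu_n)$ of probability measures is \emph{asymptotically invariant} if $\delta_S(\nu_n)\to0$ for all $S$.

\paragraph{Central sequences} Let $G$ be ICC and let $M=L(G)$, with trace $\tau$ and canonical unitaries $u_g$. For $x\in M$ we write
\[
s\cdot x=u_sxu_s^*,\qquad D_S(x)=\sum_{s\in S}\|s\cdot x-x\|_2^2 .
\]
A bounded sequence $(x_n)$ in $M$ is \emph{central} if $\|[x_n,a]\|_2\to0$ for all $a\in M$, or equivalently if $D_S(x_n)\to0$ for all $S$. The factor $M$ has \emph{property Gamma} if and only if some central sequence satisfies $\inf_n\|x_n-\tau(x_n)\|_2>0$ \cite[Corollary 3.8]{Con74}. It is \emph{McDuff} if it is isomorphic to its tensor product with the hyperfinite $\mathrm{II}_1$ factor. This holds if and only if there are two central sequences with $\inf_n\|[x_n,x_n']\|_2>0$ \cite{McD}.

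We use three standard inequalities, valid for any finite trace; see \cite[Section I]{Con76}. If $a,b$ are self-adjoint and $f$ is $1$-Lipschitz, then $\|f(a)-f(b)\|_2\leqslant\|a-b\|_2$. If $a,b$ are positive, the Powers--St{\o}rmer inequality reads
\begin{equation}\label{PS}
\|a^{1/2}-b^{1/2}\|_2^2\leqslant\|a-b\|_1 .
\end{equation}
Finally, put $e_t(a)=1_{(t,\infty)}(a)$, so that $a=\int_0^\infty e_t(a)\,dt$. If $a,b$ are positive and of trace at most $1$, Connes' inequality and \eqref{PS} give
\begin{equation}\label{Connes}
\int_0^\infty\|e_t(a)-e_t(b)\|_2^2\,dt\leqslant\|a^{1/2}-b^{1/2}\|_2\,\|a^{1/2}+b^{1/2}\|_2\leqslant 2\|a-b\|_1^{1/2}.
\end{equation}

\paragraph{Random elements} A \emph{random element} of $M$ is an element $x$ of $L^\infty(\Omega)\,\overline{\otimes}\,M$, where $\Omega$ is a probability space. We write $\|x\|_{(p)}=(\E\,\tau(|x|^p))^{1/p}$.

\begin{Lem}\label{Trunc}
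Let $c,C>0$.
\begin{enumerate}
\item[(a)] Suppose that for all $S$ and $\varepsilon>0$ there is a self-adjoint random element $x$ with
\[
\|x\|_{(4)}\leqslant C,\qquad \E\,D_S(x)\leqslant\varepsilon,\qquad\E\|x-\tau(x)\|_2^2\geqslant c .
\]
Then $M$ has property Gamma.
\item[(b)] Suppose that for all $S$ and $\varepsilon>0$ there are self-adjoint random elements $x,x'$ with
\[
\|x\|_{(8)},\|x'\|_{(8)}\leqslant C,\qquad \E\big(D_S(x)+D_S(x')\big)\leqslant\varepsilon,\qquad\E\|[x,x']\|_2^2\geqslant c .
\]
Then $M$ is McDuff.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $R\geqslant1$ and $f(t)=\max(-R,\min(t,R))$. Since $|t-f(t)|\leqslant t^2/R$, we have $\|x-f(x)\|_{(2)}\leqslant C^2/R$ in case (a) and $\|x-f(x)\|_{(4)}\leqslant C^2/R$ in case (b). In the second case, H\"older's inequality gives $\|[x,x']-[f(x),f(x')]\|_{(2)}\leqslant 4C^3/R$.

Let $W$ be the random variable $\|f(x)-\tau(f(x))\|_2^2$ in case (a) and $\|[f(x),f(x')]\|_2^2$ in case (b). We can fix $R$, depending only on $c$ and $C$, such that $\E W\geqslant c/2$. As $W\leqslant4R^4$, the event $W\geqslant c/4$ has probability at least $\alpha=c/(16R^4)$.

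Applying $f$ does not increase $D_S$. By Markov's inequality, there is therefore a point of $\Omega$ at which $W\geqslant c/4$ and $D_S(f(x))\leqslant2\varepsilon/\alpha$, and also $D_S(f(x'))\leqslant2\varepsilon/\alpha$ in case (b). Letting $S$ increase to $G$ and $\varepsilon$ tend to $0$, we obtain the required central sequences, bounded by $R$.
\end{proof}

The next lemma is a case of Lust-Piquard's non-commutative Khintchine inequality \cite{LP}. We recall a proof.

\begin{Lem}\label{Khin}
Let $a_1,\dots,a_N$ be self-adjoint random elements, and let $r_1,\dots,r_N$ be independent uniform signs, independent of the $a_j$. Then $x=\sum_jr_ja_j$ satisfies, for every integer $k\geqslant2$,
\[
\|x\|_{(2k)}^2\leqslant(2k-1)\Big\|\sum_ja_j^2\Big\|_{(k)} .
\]
\end{Lem}

\begin{proof}
Put $l=2k-2$, and let $x_j^\pm$ be obtained from $x$ by setting $r_j=\pm1$. Since $x_j^+-x_j^-=2a_j$,
\[
\E\tau(x^{2k})=\frac12\sum_j\E\tau\Big(a_j\big((x_j^+)^{l+1}-(x_j^-)^{l+1}\big)\Big)
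=\sum_j\sum_{i=0}^{l}\E\tau\big(a_j(x_j^+)^ia_j(x_j^-)^{l-i}\big).
\]
For real $\lambda,\mu$ we have $\sum_{i=0}^l\lambda^i\mu^{l-i}\leqslant\frac{l+1}2(\lambda^l+\mu^l)$, as $l$ is even. We integrate this against the positive measure on $\mathbb R^2$ given by $I\times I'\mapsto\tau(a_j1_I(x_j^+)a_j1_{I'}(x_j^-))$, and obtain
\[
\E\tau(x^{2k})\leqslant(l+1)\sum_j\E\tau(a_j^2x^l)\leqslant(2k-1)\Big\|\sum_ja_j^2\Big\|_{(k)}\|x\|_{(2k)}^{2k-2}.\qedhere
\]
\end{proof}

\paragraph{Tuples and embeddings} Two tuples $y,y'\in G^k$ have the same \emph{type} if $y_i\mapsto y_i'$ extends to an isomorphism $\gen y\to\gen{y'}$. Conjugate tuples have the same type.

\begin{Lem}\label{Average}
Let $Y\subseteq\Tup(G)$ be an amenable invariant subset, let $S\subseteq G$ be finite and let $\varepsilon>0$. There are a tuple $y_0\in Y$ and a convex combination $\Phi=\sum_{i=1}^n\nu_i\theta_i$ of unital trace preserving embeddings of $B=L(\gen{y_0})$ into $M$ such that
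\begin{equation}\label{Phi}
\sum_{s\in S}\|s\cdot\Phi(b)-\Phi(b)\|_1\leqslant\varepsilon\|b\|_1\quad\text{for all }b\in B .
\end{equation}
\end{Lem}

\begin{proof}
Take a finitely supported probability measure $\nu$ on $Y$ with $\delta_S(\nu)\leqslant\varepsilon$. The types are disjoint invariant sets, so $\delta_S(\nu)$ is the sum of the values of $\delta_S$ on the restrictions of $\nu$ to the types. Replacing $\nu$ by one of these restrictions, normalized, we may assume that $\nu$ is carried by the type of a single tuple $y_0\in Y$.

Each $y$ of this type defines a trace preserving embedding $\theta_y:B\to M$, and $s\cdot\theta_y(b)=\theta_{s\cdot y}(b)$. Put $\Phi=\sum_y\nu(y)\theta_y$. Then $s\cdot\Phi(b)-\Phi(b)=\sum_y(s\nu-\nu)(y)\,\theta_y(b)$, and \eqref{Phi} follows.
\end{proof}

\section{Property Gamma}\label{Gamma}

We first prove the criterion, and then examine the groups to which it does not apply.

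\begin{proof}[Proof of Theorem \ref{Criteria}(a)]
Fix $S$ and $\varepsilon$, and take $B$ and $\Phi=\sum_{i=1}^n\nu_i\theta_i$ from Lemma \ref{Average} with $Y=\Yinf$. The algebra $B$ is diffuse, since $\gen{y_0}$ is infinite. It therefore contains projections $q_1,\dots,q_N$ with sum $1$, each of trace $1/N$, where $N=2n$. Put $T_j=\Phi(q_j)$. These are positive elements with $\sum_jT_j=1$. The support of $T_j$ lies below $\bigvee_i\theta_i(q_j)$, so its trace is at most $n/N=1/2$.

With independent uniform signs $r_j$, set
\[
x=\sum_{j=1}^Nr_jT_j^{1/2}.
\]
Then $\|x\|_{(2)}=1$, and $\|x\|_{(4)}^2\leqslant3$ by Lemma \ref{Khin}. The signs are orthonormal, so \eqref{PS} and \eqref{Phi} give
\[
\E\,D_S(x)=\sum_j\sum_{s\in S}\|s\cdot T_j^{1/2}-T_j^{1/2}\|_2^2\leqslant\sum_j\varepsilon\,\tau(q_j)=\varepsilon .
\]
By the Cauchy--Schwarz inequality,
\[
\E\,\tau(x)^2=\sum_j\tau(T_j^{1/2})^2\leqslant\sum_j\tau(\operatorname{supp}T_j)\,\tau(T_j)\leqslant\frac12 .
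\]
Hence $\E\|x-\tau(x)\|_2^2\geqslant1/2$, and Lemma \ref{Trunc}(a) applies.
\end{proof}

If $G$ is torsion-free, then $G\setminus\{1\}\subseteq\Yinf$, so Theorem \ref{Main} is already proved in this case. The general case needs the following statement.

\begin{Prop}\label{Tail}
Let $G$ be an inner amenable ICC group such that $\Yinf$ is not amenable. There are independent random elements $g_1,g_2,\dots$ of $G$ such that the subgroups $L_n=\gen{g_i:i\geqslant n}$ have the following properties almost surely:
\begin{enumerate}
\item[(a)] $L_n$ is infinite for all $n$, and locally finite for all large $n$;
\item[(b)] $\bigcap_nL_n$ is a normal subgroup of $G$.
\end{enumerate}
\end{Prop}

\begin{proof}
All orbits in $G\setminus\{1\}$ are infinite, so an asymptotically invariant sequence on this set tends to $0$ on each finite subset. We can therefore choose, inductively, probability measures $\nu_i$ on $G$ with pairwise disjoint finite supports such that $\sum_i\|s\nu_i-\nu_i\|_1<\infty$ for every $s\in G$. Let the $g_i$ be independent, with laws $\nu_i$. They are pairwise distinct, so each $L_n$ is infinite.

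Take $S$ and $\kappa$ as in \eqref{Gap} for $\Yinf\subseteq\Tup(G)$. They do not depend on the length of the tuples. For all $m\geqslant n$ we get
\[
\mathbb P\big(\gen{g_n,\dots,g_m}\text{ is infinite}\big)\leqslant\kappa\sum_{i\geqslant n}\delta_S(\nu_i).
\]
These events increase with $m$, so the same bound holds for the probability that $L_n$ is not locally finite. The bound tends to $0$ and the $L_n$ decrease, which proves (a).

For each $g\in G$, the event $g\in\bigcap_nL_n$ is a tail event. By Kolmogorov's zero-one law, $\bigcap_nL_n$ is almost surely equal to a fixed subgroup $L$. Let $s\in G$. The laws of $(g_i)_{i\geqslant n}$ and $(sg_is^{-1})_{i\geqslant n}$ differ in total variation by at most $\sum_{i\geqslant n}\|s\nu_i-\nu_i\|_1$, which tends to $0$. The intersection of the tail subgroups is almost surely $L$ for the first sequence and $sLs^{-1}$ for the second. Hence $sLs^{-1}=L$.
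\end{proof}

A \emph{\v Cernikov group} is a finite extension of a product of finitely many Pr\"ufer groups $\Z(p^\infty)$. Such a group satisfies the minimal condition on subgroups. We use the theorem of \v Sunkov that a locally finite group whose abelian subgroups all satisfy the minimal condition is a \v Cernikov group; see \cite[Theorem 5.8]{KW}.

\begin{proof}[Proof of Theorem \ref{Main}]
Property Gamma implies inner amenability by \cite{Eff}. Conversely, let $G$ be inner amenable. By Theorem \ref{Criteria}(a), it suffices to show that $\Yinf$ is amenable. Suppose that it is not, and fix an outcome for which both conclusions of Proposition \ref{Tail} hold.

By hypothesis, every abelian torsion subgroup of $G$ has a finite socle, and so satisfies the minimal condition. Hence $L_n$ is a \v Cernikov group for large $n$, and the decreasing sequence $(L_n)$ is eventually constant. Thus $L=\bigcap_nL_n$ is an infinite \v Cernikov group, normal in $G$. Its smallest subgroup of finite index is a non-trivial product $D$ of finitely many Pr\"ufer groups. For a suitable prime $p$, the subgroup $\{g\in D:g^p=1\}$ is finite, non-trivial and characteristic in $L$, hence normal in $G$. This is impossible in an ICC group.
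\end{proof}

\begin{proof}[Proof of Corollary \ref{HNN}]
Finite subgroups of $G$ are conjugate into $\Lambda$, so Theorem \ref{Main} applies. By \cite[Theorem 1.2]{DTW}, a non-ascending HNN extension is inner amenable if and only if a mean as in the statement exists.
\end{proof}

In the same way, the criterion of \cite[Theorem 1.1]{DTW} for inner amenability of a non-degenerate amalgam is a criterion for property Gamma, provided that the amalgam is ICC and the finite subgroups of its factors have bounded order.

\begin{Ex}
For $|m|\neq|n|$, the group $BS(m,n)$ is torsion-free, and it is ICC and inner amenable by \cite{Sta}. We recover Ozawa's result that its factor has property Gamma.
\end{Ex}

\begin{Ex}
Let $\Gamma$ act by automorphisms on a compact connected metrizable abelian group $X$, with Haar measure. The action is strongly ergodic if and only if it has spectral gap. For tori and solenoids, see \cite{BG,BF}.
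\end{Ex}

\begin{proof}
Spectral gap always implies strong ergodicity. The dual group $A$ of $X$ is torsion-free, and $L^\infty(X)=L(A)$. If there is no spectral gap, the $\Gamma$-set $A\setminus\{0\}$ is amenable. The proofs of Lemma \ref{Trunc}(a), Lemma \ref{Average} and Theorem \ref{Criteria}(a) apply unchanged to the action of $\Gamma$ on $L(A)$. They give a bounded asymptotically invariant sequence of functions that stays away from the constants in $L^2$. So the action is not strongly ergodic.
\end{proof}

\section{The McDuff property}\label{McDuff}

The map $\Phi$ of Lemma \ref{Average} is an average of homomorphisms, and averaging could destroy non-commutativity. We show that it does not do so on sufficiently small corners of $B$. The first lemma is a variant of Popa's local quantization principle \cite[Appendix A.1]{Pop}.

\begin{Lem}\label{Quant}
Let $Q$ be a von Neumann algebra with a finite faithful normal trace $\Tr$, and let $B\subseteq Q$ be a unital von Neumann subalgebra of type $\mathrm{II}_1$. Let $J\in Q$ be positive and let $\delta>0$. There are projections $q_1,\dots,q_N\in B$ with sum $1$, a unital copy of $M_2(\C)$ in $B$ commuting with the $q_j$, and a positive $a\in Q$ commuting with the $q_j$ and with this copy, such that
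\[
\Tr(a)=\Tr(J)\quad\text{and}\quad\Big\|\sum_jq_jJq_j-a\Big\|_1\leqslant\delta .
\]
\end{Lem}

\begin{proof}
For a finite partition of unity $q=(q_j)$ by projections of $B$, put $J_q=\sum_jq_jJq_j$. Given $\eta>0$, choose $q$ such that $\|J_q\|_2^2$ is within $\eta^2$ of its infimum over all partitions.

Let $v\in B$ be a self-adjoint unitary commuting with the $q_j$, and let $q'$ be the refinement of $q$ by the spectral projections of $v$. Then $J_{q'}=\frac12(J_q+vJ_qv)$ is the orthogonal projection of $J_q$ onto the commutant of $v$. Therefore
\[
\|J_q-vJ_qv\|_2^2=4\big(\|J_q\|_2^2-\|J_{q'}\|_2^2\big)\leqslant4\eta^2 .
\]

Each non-zero corner $q_jBq_j$ is of type $\mathrm{II}_1$ and contains a unital copy of $M_2(\C)$. Adding their matrix units gives a unital copy in $B$ that commutes with the $q_j$. Let $v_0=1$, let $v_1,v_2,v_3$ be its Pauli matrices, and put $a=\frac14\sum_iv_iJ_qv_i$. This element is positive, has trace $\Tr(J)$, and commutes with the $q_j$ and the $v_i$. Moreover $\|J_q-a\|_1\leqslant2\eta\Tr(1)^{1/2}$, which is at most $\delta$ for small $\eta$.
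\end{proof}

\begin{Lem}\label{NonComm}
Let $B$ be a tracial von Neumann algebra of type $\mathrm{II}_1$, and let $\Phi=\sum_{i=1}^n\nu_i\theta_i$ be a convex combination of unital trace preserving embeddings of $B$ into $M$. There are projections $q_1,\dots,q_N\in B$ with sum $1$, and projections $p,p'\in B$ commuting with them, such that
\[
\sum_j\int_0^1\big\|\big[e_t(\Phi(q_jp)),\,e_t(\Phi(q_jp'))\big]\big\|_2^2\,dt\geqslant\frac19 .
\]
\end{Lem}

\begin{proof}
Let $Q=M_n(\C)\otimes M$, and let $\Tr$ be the tensor product of the unnormalized matrix trace with $\tau$. Identify $b\in B$ with $\operatorname{diag}(\theta_1(b),\dots,\theta_n(b))$. The scalar matrix $J=(\sqrt{\nu_i\nu_k})_{i,k}$ is a projection of rank one. The map $x\mapsto J\otimes x$ identifies $(M,\tau)$ with $(JQJ,\Tr)$, and with this identification $\Phi(b)=JbJ$.

Apply Lemma \ref{Quant} with a small $\delta$, and write $J_q=\sum_jq_jJq_j$. Both $J_q$ and $a$ have trace $1$. In the copy of $M_2(\C)$, take
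\[
p=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad p'=\frac12\begin{pmatrix}1&1\\1&1\end{pmatrix},\qquad\text{so that}\quad|[p,p']|^2=\frac14 .
\]
Put $h=J_q^{1/2}pJ_q^{1/2}$ and $h'=J_q^{1/2}p'J_q^{1/2}$. These elements commute with the $q_j$.

Since $Q$ is finite, the polar decomposition of $q_jJ$ can be written $q_jJ=q_jJ_q^{1/2}U_j$ with $U_j\in Q$ unitary. Then
\[
\Phi(q_jp)=(q_jJ)^*p\,(q_jJ)=U_j^*(q_jh)U_j ,
\]
and likewise $\Phi(q_jp')=U_j^*(q_jh')U_j$. For $t>0$ we have $e_t(q_jh)=q_je_t(h)$ and $e_t(q_jh')=q_je_t(h')$, and these vanish for $t\geqslant1$. The quantity to be estimated is thus
\[
I=\int_0^\infty\|[e_t(h),e_t(h')]\|_2^2\,dt .
\]

We compare $h$ with $ap=a^{1/2}pa^{1/2}$. By H\"older's inequality and \eqref{PS},
\[
\|h-ap\|_1\leqslant2\|J_q^{1/2}-a^{1/2}\|_2\leqslant2\delta^{1/2}.
\]
As $e_t(ap)=e_t(a)p$, inequality \eqref{Connes} gives $\int_0^\infty\|e_t(h)-e_t(a)p\|_2^2\,dt\leqslant3\delta^{1/4}$. The same holds for $h'$ and $p'$. On the other hand,
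\[
\int_0^\infty\|[e_t(a)p,e_t(a)p']\|_2^2\,dt=\frac14\int_0^\infty\Tr(e_t(a))\,dt=\frac14 .
\]
Any contractions satisfy $\|[e,e']-[f,f']\|_2\leqslant2\|e-f\|_2+2\|e'-f'\|_2$. Minkowski's inequality now gives $I^{1/2}\geqslant\frac12-4(3\delta^{1/4})^{1/2}$, which is at least $\frac13$ for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Criteria}(b)]
Fix $S$ and $\varepsilon$, and take $y_0$, $B$ and $\Phi$ from Lemma \ref{Average} with $Y=\Ynva$. By a theorem of Kaniuth \cite{Kan}, if a group von Neumann algebra has a non-zero summand of type I, then the elements with finite conjugacy class form a subgroup of finite index. A finitely generated group with this property is virtually abelian. Hence $B=L(\gen{y_0})$ is of type $\mathrm{II}_1$.

Take $q_j,p,p'$ from Lemma \ref{NonComm}, and put $T_j=\Phi(q_jp)$ and $T_j'=\Phi(q_jp')$. Let $t_j$ be uniform in $(0,1)$ and let $r_j,r_j'$ be uniform signs, all independent. Set
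\[
x=\sum_jr_j\,e_{t_j}(T_j),\qquad x'=\sum_jr_j'\,e_{t_j}(T_j').
\]
We check the three conditions of Lemma \ref{Trunc}(b).

The products $r_jr_k'$ are orthonormal. Keeping only the terms with $j=k$, we get
\[
\E\|[x,x']\|_2^2=\sum_{j,k}\E\big\|[e_{t_j}(T_j),e_{t_k}(T_k')]\big\|_2^2\geqslant\frac19 .
\]

Next, apply \eqref{Connes} to $\bigoplus_jT_j$ and $\bigoplus_js\cdot T_j$ in the direct sum of $N$ copies of $M$, equipped with the sum of the traces. Both elements have trace $\tau(p)\leqslant1$. Together with \eqref{Phi}, this gives
\[
\E\|s\cdot x-x\|_2^2=\sum_j\int_0^1\|e_t(s\cdot T_j)-e_t(T_j)\|_2^2\,dt\leqslant2\varepsilon^{1/2}\qquad(s\in S).
\]
The same bound holds for $x'$. Thus $\E(D_S(x)+D_S(x'))\leqslant4|S|\varepsilon^{1/2}$, which is as small as we wish.

Finally, let $z=\sum_je_{t_j}(T_j)$. Then $\E z=\sum_jT_j=\Phi(p)\leqslant1$. If $\tilde z$ is an independent copy of $z$, the summands of $z-\tilde z$ are independent and symmetric, so multiplying them by the signs $r_j$ does not change their joint law. It follows that
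\[
\|z-\E z\|_{(k)}\leqslant\|z-\tilde z\|_{(k)}\leqslant2\|x\|_{(k)} .
\]
Lemma \ref{Khin} then yields $\|x\|_{(2k)}^2\leqslant(2k-1)(1+2\|x\|_{(k)})$. Starting from $\|x\|_{(2)}\leqslant1$, we obtain $\|x\|_{(4)}\leqslant3$ and then $\|x\|_{(8)}\leqslant7$. The same argument applies to $x'$.
\end{proof}

\begin{Ex}
Let $G$ be ICC and let $H$ be a finitely generated subgroup whose centralizer is co-amenable in $G$. If $H$ is infinite, then $L(G)$ has property Gamma. If $H$ is not virtually abelian, then $L(G)$ is McDuff. Indeed, the orbit of a generating tuple of $H$ is the amenable $G$-set $G/C_G(H)$. In contrast with the wreath products of \cite{KP}, the conjugates of $H$ need not commute.
\end{Ex}

The last example shows that the condition in Theorem \ref{Criteria}(b) is not necessary, even without torsion. In particular, the bound on the ranks cannot be removed from Theorem \ref{Structure}(a).

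\begin{Ex}
There is a torsion-free ICC group $G$ such that $L(G)$ is McDuff and $\Ynva$ is empty.
\end{Ex}

\begin{proof}
Put $W_1=\Z$ and $W_{i+1}=\Z[W_i/N_i]\rtimes W_i$, where $N_i$ is a normal subgroup of finite index in $W_i$. Each $W_i$ is finitely generated, torsion-free and virtually abelian, hence residually finite. By a diagonal enumeration, we can choose the $N_i$ so that every non-trivial element $g$ of $G=\bigcup_iW_i$ lies in $W_i\setminus N_i$ for some $i$. Then $g$ acts non-trivially on $\Z[W_i/N_i]$, so it has infinitely many conjugates. Thus $G$ is ICC and amenable, and $L(G)$ is the hyperfinite $\mathrm{II}_1$ factor \cite{Con76}.
\end{proof}

\section{Central sequences and commensurated subgroups}\label{Comm}

Let $A\cong\Z^d$ be a commensurated subgroup of $G$, and put $V=A\otimes\Q$. Conjugation by $g\in G$ is an isomorphism between two subgroups of finite index of $A$, so it defines $\rho(g)\in GL(V)$. The holonomy of $A$ is the group $\rho(G)$. The kernel of $\rho$ consists of the elements that centralize a subgroup of finite index of $A$. If $g^k\in A$ for some $k\geqslant1$, we put $\pi(g)=g^k\otimes\frac1k\in V$. This does not depend on $k$, and $\pi(sgs^{-1})=\rho(s)\pi(g)$.

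Given a sequence of probability measures, we say that a property holds \emph{asymptotically almost surely} (a.a.s.) if its probability tends to $1$. We will use twice the consequence of Schur's theorem that a torsion-free group whose centre has finite index is abelian.

We also need relative squares, as in \cite[Section 3.1]{DTW}. Let $\varphi:Z\to Z'$ be an equivariant map of countable $G$-sets. Let $\nu$ be a probability measure on $Z$, with restrictions $\nu_w$ to the fibres of $\varphi$. Its \emph{relative square} is the probability measure $\sum_w\nu_w\otimes\nu_w/\|\nu_w\|_1$ on $Z\times Z$, where zero terms are omitted. Both its marginals equal $\nu$, and it has two further properties.
\begin{enumerate}
\item[(R1)] The relative squares of an asymptotically invariant sequence are asymptotically invariant. Indeed, $f\mapsto f\otimes f/\|f\|_1$ is $3$-Lipschitz on non-negative $\ell^1$ functions.
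\item[(R2)] If $h\in G$ preserves each fibre of $\varphi$, then applying $h$ to the first coordinate changes the relative square by $\|h\nu-\nu\|_1$ in norm.
\end{enumerate}

\begin{Prop}\label{Locate}
Let $G$ be a torsion-free group whose abelian subgroups have bounded rank, and suppose that $\Ynva$ is not amenable. There are a commensurated subgroup $A\cong\Z^d$, with $d\geqslant0$, and a virtually abelian subgroup $C$ such that:
\begin{enumerate}
\item[(a)] for every asymptotically invariant sequence on $\Tup(G)$, the subgroup $\gen y\cap A$ has finite index in $\gen y$ a.a.s.;
\item[(b)] the holonomy of $A$ is amenable;
\item[(c)] every asymptotically invariant sequence $(\nu_n)$ on $G$ satisfies $\nu_n(C)\to1$.
\end{enumerate}
\end{Prop}

\begin{proof}
\emph{Step 1: the subgroup $A$.} Let $Y_r$ be the set of tuples $y$ such that $\gen y$ is virtually $\Z^r$. The set $Y_0$ is amenable, since it contains a fixed point, and $Y_r$ is empty for large $r$. Let $d$ be the largest integer such that $Y_d$ is amenable, and let $(\beta_n)$ be an asymptotically invariant sequence on $Y_d$. The complement of $Y_0\cup\dots\cup Y_d$ in $\Tup(G)$ is a finite union of non-amenable invariant sets.

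Let $(\nu_n)$ be any asymptotically invariant sequence on $\Tup(G)$, and let $(b,y)$ have law $\beta_n\times\nu_n$. By \eqref{Gap}, the group $\gen{b,y}$ is a.a.s.\ virtually $\Z^r$ for some $r\leqslant d$. Hence
\begin{equation}\label{Index}
\gen b\text{ has finite index in }\gen{b,y}\text{ a.a.s.}
\end{equation}
Apply this to $\nu_n=\beta_{k(n)}$, for an arbitrary sequence $k(n)\geqslant n$. We find that $\gen b$ and $\gen y$ are a.a.s.\ commensurable. Let $\gamma_n$ be the law of the commensurability class of $\gen b$ under $\beta_n$. We have shown that
\[
\sum_c\gamma_n(c)\gamma_k(c)\to1\quad\text{as }n,k\to\infty .
\]
Taking $k=n$, we see that $\gamma_n$ has an atom whose mass tends to $1$. Taking $k\neq n$, we see that this atom is eventually a fixed class $c$. As $(\gamma_n)$ is asymptotically invariant, $c$ is fixed by conjugation. Any free abelian group $A$ in the class $c$ is therefore commensurated, and (a) follows from \eqref{Index}.

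\medskip
\emph{Step 2: the holonomy.} For each type of tuple in $Y_d$, choose $d$ words whose values at a tuple $b$ of this type generate a free abelian subgroup of finite index in $\gen b$. If $\gen b$ is commensurable with $A$, the images of these values under $\pi$ form an ordered basis of $V$, which depends equivariantly on $b$. So the set of ordered bases of $V$ is an amenable $G$-set. The group $\rho(G)$ acts freely on it, and is therefore amenable. This proves (b). From now on, $N$ denotes the kernel of $\rho$.

\medskip
\emph{Step 3: if $(\nu_n)$ is asymptotically invariant on $N$ and $g$ has law $\nu_n$, then each $h\in N$ commutes with $g$ a.a.s.} By (a), we may assume that $\nu_n$ is carried by the invariant set of elements of $N$ that have a power in $A$. Let $(g,g')$ be distributed according to the relative square of $\nu_n$ over $\pi$.

By (R1) and (a), the subgroup $\gen{g,g'}\cap A$ has finite index in $\gen{g,g'}$ a.a.s. Since $g,g'\in N$, the centre of $\gen{g,g'}$ then has finite index, so $g$ and $g'$ commute. The equality $\pi(g)=\pi(g')$ means that $g^k=g'^k$ for some $k\geqslant1$. As $G$ is torsion-free, $g=g'$ a.a.s. Conjugation by $h$ preserves the fibres of $\pi$, so (R2) shows that $hgh^{-1}=g'$ a.a.s.\ as well. Hence $hgh^{-1}=g$ a.a.s.

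\medskip
\emph{Step 4: if $(\nu_n)$ is asymptotically invariant on $G$ and $g$ has law $\nu_n$, then each element of $[N,N]$ commutes with $g$ a.a.s.} Fix $h,h'\in N$, and put $z(h)=ghg^{-1}h^{-1}$. Let $(g,g')$ be distributed according to the relative square of $\nu_n$ over $\rho$, where $G$ acts on $\rho(G)$ by conjugation.

The element $gg'^{-1}$ lies in $N$ and its laws are asymptotically invariant, so it commutes with $h$ a.a.s.\ by Step 3. By (R2), so does $(h'gh'^{-1})g'^{-1}$. Multiplying the first element by the inverse of the second, we find that
\begin{equation}\label{Commute}
z(h')\text{ commutes with }h\text{ a.a.s.}
\end{equation}
The laws of $g^{-1}$ are also asymptotically invariant, so $g^{-1}h'gh'^{-1}$ commutes with $h$ a.a.s. Conjugating by $g$, we see that $z(h')^{-1}$ commutes with $ghg^{-1}$ a.a.s. With \eqref{Commute}, this shows that $z(h')$ commutes with $z(h)$ a.a.s.

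These statements hold for all pairs of elements of $N$. So, a.a.s., $z(h)$ and $z(h')$ commute with each other and with both $h$ and $h'$. Consequently
\[
g[h,h']g^{-1}=[z(h)h,\,z(h')h']=[h,h']\quad\text{a.a.s.},
\]
which proves the claim.

\medskip
\emph{Step 5: the subgroup $C$.} The group $G/[N,N]$ is amenable, by (b). Take $S$ and $\kappa$ as in \eqref{Gap} for $\Ynva\subseteq\Tup(G)$. Choose a finite set $F\subseteq G$ that maps injectively onto a set $\bar F\subseteq G/[N,N]$ with
\[
\sum_{s\in S}|s\bar F\,\triangle\,\bar F|<|F|/\kappa .
\]
Let $C$ be the centralizer of the finite set $[N,N]\cap F^{-1}SF$. By Step 4, it satisfies (c).

Let $y$ be a tuple of elements of $C$, and let $\nu$ be the average of the Dirac masses at the tuples $f\cdot y$, for $f\in F$. If $s\in S$, $f,f'\in F$ and $sf\in f'[N,N]$, then $sf\cdot y=f'\cdot y$. Hence $\delta_S(\nu)<1/\kappa$. By \eqref{Gap}, the orbit of $y$ is not contained in $\Ynva$. So every finitely generated subgroup $E$ of $C$ is virtually abelian.

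Take a normal subgroup $\Z^r$ of finite index in such an $E$. Its centralizer in $E$ has a centre of finite index, and so is abelian. The quotient of $E$ by this centralizer is a finite subgroup of $GL_r(\Z)$. As $r$ is bounded, Minkowski's theorem bounds its order by an integer $j$ independent of $E$.

Write $C$ as an increasing union of finitely generated groups $E_k$. Each $E_k$ has a finite non-empty set of abelian subgroups of index at most $j$. By K\"onig's lemma, we can choose one in each $E_k$, compatibly with intersections. Their union is an abelian subgroup of index at most $j$ in $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Structure}]
(a) One implication is Theorem \ref{Criteria}(b). Suppose that $\Ynva$ is not amenable, and let $C$ be as in Proposition \ref{Locate}. Let $C_0$ be an abelian subgroup of finite index $j$ in $C$.

If $(x_n)$ is a central sequence of unitaries, the squared moduli of the Fourier coefficients of the $x_n$ form an asymptotically invariant sequence on $G$. Hence $\|x_n-E_{L(C)}(x_n)\|_2\to0$. By linearity, this holds for all central sequences.

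A McDuff factor has a central sequence of unital systems of matrix units of size $j+1$. For $M=L(G)$, such a sequence would give a unital embedding of $M_{j+1}(\C)$ into the tracial ultrapower $L(C)^\omega$. But $L(C)^\omega$ embeds in $M_j(L(C_0)^\omega)$, whose irreducible representations have dimension $j$. So $L(G)$ is not McDuff.

(b) By (a), the set $\Ynva$ is not amenable. Suppose that $L(G)$ has property Gamma. Then there is an asymptotically invariant sequence on $G\setminus\{1\}$. As $G$ is torsion-free, Proposition \ref{Locate}(a) shows that the subgroup $A$ is non-trivial. Its holonomy is amenable by Proposition \ref{Locate}(b).

Conversely, let $A\cong\Z^d$, $d\geqslant1$, be commensurated with amenable holonomy. Given $S$ and $\varepsilon$, there is a finitely supported probability measure $\nu$ on $V\setminus\{0\}$ with $\delta_S(\nu)\leqslant\varepsilon$. Dilating $\nu$ by a positive integer does not change $\delta_S(\nu)$. We may therefore assume that $\nu$ is carried by $A\cap\bigcap_{s\in S}s^{-1}As$. On this subgroup, conjugation by $s\in S$ coincides with $\rho(s)$. Thus $\delta_S(\nu)\leqslant\varepsilon$ also holds when $\nu$ is viewed as a measure on $G\setminus\{1\}$. So $G$ is inner amenable, and Theorem \ref{Main} applies.
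\end{proof}

\begin{Ex}
Let $G$ be the fundamental group of a finite graph of groups whose vertex and edge groups are all isomorphic to $\Z^k$, $k\geqslant1$. Suppose that $G$ is ICC and fixes no vertex, edge, end or pair of ends of its Bass--Serre tree. Then $L(G)$ is not McDuff. It has property Gamma if and only if the holonomy of a vertex group acts through an amenable group on some non-zero invariant subspace of $\Q^k$.
\end{Ex}

\begin{proof}
The group $G$ is torsion-free, of cohomological dimension at most $k+1$, and its vertex groups are commensurable with one another. By \cite[Theorem 1.3]{DTW}, some vertex group $\Lambda$ has full measure for every conjugation invariant mean. Hence central sequences lie asymptotically in the abelian algebra $L(\Lambda)$, and $L(G)$ is not McDuff.

Suppose that $L(G)$ has property Gamma, and let $A\neq\{1\}$ be given by Proposition \ref{Locate}. The values of the $d$ words in Step 2 of its proof have asymptotically invariant laws, so they lie in $\Lambda$ a.a.s. Thus $A\cap\Lambda$ has finite index in $A$, and it spans a subspace of $\Lambda\otimes\Q$ as required. Conversely, if $W$ is such a subspace, then $W\cap\Lambda$ is commensurated with amenable holonomy, and Theorem \ref{Structure}(b) applies.
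\end{proof}

\end{document}
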